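\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\ra{\rightarrow}
\def\ol{\overline}
\def\wt{\widetilde}
\def\mc{\mathcal}
\def\bb{\mathbb}
\def\Bun{\mathrm{Bun}}
\def\Gr{\mathrm{Gr}}
\def\IC{\mathrm{IC}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\D{\mathrm{D}}
\def\Ad{\mathrm{Ad}}
\def\Hom{\mathrm{Hom}}
\def\Ext{\mathrm{Ext}}
\def\Sym{\mathrm{Sym}}
\def\Rep{\mathrm{Rep}}
\def\Ind{\mathrm{Ind}}
\def\Spd{\mathrm{Spd}}
\def\Spa{\mathrm{Spa}}
\def\colim{\mathop{\rm colim}\nolimits}
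\def\pD{{}^{p}\mathrm{D}}
\def\pH{{}^{p}H}
\def\hg{\hat{\mathfrak g}}
\def\cO{\mathcal O}
\def\Gm{\mathbb G_m}
\def\Zr{Z_e^{\mathrm{red}}}
\def\Coh{\mathrm{Coh}}

\title{Arthur's $\SL_2$, Torsion Vanishing, and Monodromy for $\ell$-Modular Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fargues and Scholze attach a semisimple $L$-parameter to every irreducible smooth $\ol{\bb F}_\ell$-representation $\pi$ of a reductive $p$-adic group $G$. For $\ell>d=\dim G$, we attach to $\pi$ a second invariant, a nilpotent orbit in the dual Lie algebra, and prove that it behaves like Arthur's $\SL_2$. Its weights bound the perverse degrees in which $\pi$ occurs in Hecke transforms of perverse sheaves on $\Bun_G$, and the bounds are sharp enough to characterize the orbit. For split $G$ and $\ell>d(d+1)$, we show that the orbit is compatible with the Fargues--Scholze parameter, so that $\pi$ acquires a Weil--Deligne parameter. We deduce a vanishing range for each irreducible representation in the torsion cohomology of compact Shimura varieties of Hodge type, at arbitrary level at $p$. We assume neither genericity nor banality, and we use no classical local Langlands correspondence.
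\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Generic Parameters and Arthur's $\SL_2$}
Let $G$ be a connected reductive group over a finite extension $E/\bb Q_p$, and let $\Bun_G$ be the stack of $G$-bundles on the Fargues--Fontaine curve. The cohomology of local and global Shimura varieties is obtained by applying Hecke operators to sheaves on $\Bun_G$. The degrees in which it lives are therefore governed by the failure of these operators to be perverse $t$-exact.

Hamann \cite{Ham} used geometric Eisenstein series to show that, at a sufficiently generic toral parameter, the relevant parts of the cohomology of local shtuka spaces lie in a single degree. This holds with torsion coefficients, provided that the correspondence of \cite{FS} agrees with a classical one. Hamann and Lee \cite{HL} deduced $t$-exactness statements, extended the torsion vanishing theorem of Caraiani--Scholze \cite{CS}, and conjectured $t$-exactness at all suitably generic parameters. Yang--Zhu \cite{YZ} have since treated generic unramified parameters, and Castro \cite{Cas} obtains $t$-exactness at generic parameters for groups satisfying additional hypotheses.

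Away from the generic locus, the semisimple parameter cannot tell us in which degrees a representation occurs. The trivial and Steinberg representations of $\GL_2$ have the same semisimple parameter, and only the first is found outside the middle degree. With complex coefficients, the missing invariant is the $\SL_2$ of Arthur's conjectures. With coefficients in $\ol{\bb F}_\ell$, much less is known. Vign\'eras \cite{Vig} constructed a correspondence for $\GL_n$ which includes a nilpotent operator, and Dat \cite{Dat} proposed that such operators should be realized as Lefschetz operators. Boyer \cite{Boy} and Koshikawa \cite{Kos} proved degree bounds of Arthur type for Harris--Taylor Shimura varieties. For a general group one cannot imitate the definition of the nilpotent operator in characteristic zero, since temperedness has no meaning and the Langlands quotient theorem fails (see the example in \cite[\S10.2]{Ham}).

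The geometric Langlands program suggests another definition. There the derived Satake category filters the automorphic category by nilpotent orbits \cite{AG,GLR}, and F{\ae}rgeman--Raskin \cite{FR} proved that Hecke operators are $t$-exact on the tempered quotient, the piece belonging to the zero orbit. Related results on other orbits and on modular coefficients are in \cite{DF} and \cite{Tay}. We construct the whole filtration over the Fargues--Fontaine curve with modular coefficients, prove that it is compatible with the perverse $t$-structure, and read off the missing invariant.

\subsection{The Arthur Filtration over the Fargues--Fontaine Curve}
Put $\Lambda=\ol{\bb F}_\ell$ and $d=\dim G$, and assume that $\ell\ne p$ and $\ell>d$. An irreducible smooth $\Lambda$-representation $\pi$ of $J_b(E)$, for $b\in B(G)$, has an intermediate extension $\IC(b,\pi)$, which is a simple perverse sheaf on $\Bun_G$. We say that $\pi$ \emph{occurs in degree $i$} in a complex $A$ if $\IC(b,\pi)$ is a subquotient of $\pH^i(A)$. For $b=1$, this just says that $\pi$ is a subquotient of the $i$th cohomology of the stalk of $A$ at the trivial bundle.

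A nilpotent orbit $C\subset\hg$ has a dominant associated cocharacter $h_C$. For a nonzero $V\in\Rep(\hat G)$, let $m_C(V)$ be the largest weight of $h_C$ on $V$. As in \cite{Ham}, we use the Hecke operators $T_V$ attached to tilting modules. The indecomposable tilting module $\mc T_\lambda$ has $m_C(\mc T_\lambda)=\langle\lambda,h_C\rangle$.

\begin{theorem}[Theorems \ref{thm:bound} and \ref{thm:sharp}, Corollary \ref{cor:shortest}]\label{thm:introA}
Let $G$ be arbitrary. To every irreducible smooth $\Lambda$-representation $\pi$ of $J_b(E)$ one can attach a nilpotent orbit $C=C(\pi)\subset\hg$ such that the following hold for every tilting module $V$, with $m=m_C(V)$.
\begin{enumerate}
\item If $A$ is perverse and $\pi$ occurs in degree $i$ in $T_V(A)$, then $|i|\le m$.
\item If the weight space $V_m$ of $h_C$ has dimension prime to $\ell$, then $\pi$ occurs in degree $m$ in $T_V(A)$ for some perverse $A$.
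\end{enumerate}
These properties determine $C(\pi)$.
\end{theorem}

For example, the trivial representation gives the regular orbit. For $\GL_2$, the orbit is nonzero exactly when $\pi$ is a character, whatever the order of $q$ modulo $\ell$. The orbit is defined without reference to the Weil group. Nevertheless, it is the orbit of a monodromy operator for the Fargues--Scholze parameter.

\begin{theorem}[Theorem \ref{thm:WD}]\label{thm:introB}
Suppose that $G$ is split and $\ell>d(d+1)$. To every $\pi$ as above one can attach a conjugacy class of pairs $(\phi_\pi,N_\pi)$, with $\phi_\pi:W_E\ra\hat G(\Lambda)$ continuous, such that
\[ N_\pi\in C(\pi),\qquad \Ad(\phi_\pi(w))N_\pi=|w|N_\pi,\qquad \phi_\pi^{\mathrm{ss}}=\phi_\pi^{\mathrm{FS}}. \]
\end{theorem}

Here $\phi_\pi^{\mathrm{FS}}$ is viewed in $\hat G$ through the twisted embedding of \cite[\S IX.7.1]{FS}. Taking $b$ basic, the theorem covers the extended pure inner forms of $G$. Globally, we obtain a torsion form of the bound predicted by Arthur's conjectures.

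\begin{corollary}[Corollary \ref{cor:Shimura}]
Let $\mathrm{Sh}$ be a compact Shimura variety of Hodge type, with group $G$ at $p$, Hodge cocharacter $\mu$, and dimension $d_\mu$. If an irreducible representation $\pi$ of $G(\bb Q_p)$ is a subquotient of $H^{d_\mu+i}(\mathrm{Sh}_{K^p},\Lambda)$, then $|i|\le\langle\mu,h_{C(\pi)}\rangle$.
\end{corollary}

All of this rests on a structural result. Equivariant coherent sheaves on $\hg$ act on $\D(\Bun_G,\Lambda)$. Each closed union of orbits $Z$ in the nilpotent cone therefore gives a local cohomology functor $\Gamma_Z$, which commutes with Hecke operators.

\begin{theorem}[Theorem \ref{thm:exact}, Corollary \ref{cor:Serre}]
The functors $\Gamma_Z$ are right $t$-exact. The kernel of $\Gamma_Z$ is stable under perverse truncation, and its perverse objects form a Serre subcategory.
\end{theorem}

The proof has a geometric half and a spectral half. The geometric half is an Artin vanishing theorem. Artin vanishing on affinoids is known for Zariski-constructible sheaves \cite{Han,BM} and false for general ones, and sheaves pulled back from $\Bun_G$ are far from Zariski-constructible. We prove it for locally acyclic sheaves by shrinking the domain of a nonzero class of top degree until it survives in a stalk. It follows that the $*$-extensions from Schubert cells, suitably shifted, act by right $t$-exact functors. On the spectral side, these kernels are closely related to the direct images of dominant line bundles on the Springer resolution. Achar and Hardesty \cite{AH2}, in their proof of the relative Humphreys conjecture, showed that extensions of these direct images give complexes supported on any prescribed orbit closure. We build $\Gamma_Z$ from their complexes.

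\begin{remark}
We expect Theorem \ref{thm:introB} to recover Vign\'eras' correspondence for $\GL_n$, in the normalization where generic representations have $N=0$. We do not prove this, and we compute the orbit of every representation only for $n=2$. The bounds on $\ell$ depend only on $\dim G$, so they allow non-banal primes, but we have not tried to optimize them.
\end{remark}

In \S3, we prove the Artin vanishing theorem. In \S4, we set up the derived Satake functor and recall the results of Achar--Hardesty. In \S5, we construct the filtration and prove Theorem \ref{thm:introA}. In \S6, we bring in the Weil group and prove Theorem \ref{thm:introB}. Examples and applications are in \S7.

\section{Notation}
\begin{itemize}
\item The field $E$ has residue cardinality $q$ and Weil group $W_E$. We fix $\sqrt q\in\Lambda=\ol{\bb F}_\ell$ and write $|\cdot|:W_E\ra\Lambda^*$ for the cyclotomic character.

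\item We always assume that $\ell\neq p$ and $\ell>d=\dim G$. The dual group $\hat G$ is taken over $\Lambda$, with Lie algebra $\hg$ and nilpotent cone $\mc N$. The prime $\ell$ is very good, and $\hg\simeq\hg^*$ is tilting. Its exterior powers are summands of its tensor powers, so they are tilting as well. The modules $\Sym^n\hg$ have good filtrations \cite[II.4.22]{Jan}.

\item For a nilpotent orbit $C$, we choose $e\in C$ with associated cocharacter $h=h_C$, and we let $f$ be the opposite member of the $\mathfrak{sl}_2$-triple. The centralizer of $e$ is $Z_e=\Zr\ltimes U_e$. The group $\Zr$ centralizes $h$ and $f$, and $h$ has positive weights on $\mathrm{Lie}(U_e)$; see \cite{Jan2}. The weights of $h$ on $\hg$ are smaller than $\ell$, so $\hg$ is a semisimple $\mathfrak{sl}_2$-module.

\item If $C'\subset\ol C$, then $m_{C'}(V)\le m_C(V)$. Indeed, the closure order and the cocharacters $h_C$ are the same as in characteristic zero, where $m_C(V)$ is the largest $k$ such that $e^k\ne0$ on $V$. Also $m_C(V^*)=m_C(V)$.

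\item We put $\mc D=\D_{\text{\'et}}(\Bun_G,\Lambda)$, viewed as a stable $\infty$-category. The strata are $j_b:\Bun_G^b\ra\Bun_G$, and $d_b=\langle2\rho,\nu_b\rangle$. An object $A$ lies in $\pD^{\le0}$ if each $j_b^*A$ lies in degrees $\le d_b$, and in $\pD^{\ge0}$ if each $j_b^!A$ lies in degrees $\ge d_b$. ULA means universally locally acyclic. By \cite[Theorem V.7.1]{FS}, $j_{b!}\pi$ is ULA if $\pi$ is admissible. Irreducible representations are admissible, so $\mathrm{End}(\IC(b,\pi))=\Lambda$.

\item We fix a complete algebraically closed extension $F^\sharp/E$ with value group $\bb R_{>0}$. Its tilt is $F$ and its residue field is $k$. Base change of $\Bun_G$ to $F$ does not change $\mc D$ \cite[Corollary V.2.3]{FS}. We write $\xi$ for a uniformizer of $B_{\mathrm{dR}}^+$.

\item We let $\mc H$ be the category of ULA complexes with bounded support on the local Hecke stack at $F^\sharp$. It is generated by the Satake sheaves $\mc S_V$. It acts on $\mc D$ by convolution, and $\mc S_V\star A=T_V(A)$. These functors preserve colimits, compact objects and ULA objects \cite[Theorem IX.2.2]{FS}. An object of a monoidal category acting on $\mc D$ is called \emph{right exact} if it preserves $\pD^{\le0}$. This property is stable under products in the monoidal structure, extensions, summands and colimits.

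\item For a dominant cocharacter $\lambda$, the Schubert cell $\Gr_\lambda$ has dimension $d_\lambda=\langle2\rho,\lambda\rangle$. It fibers over a flag variety $G/P_\lambda$, whose dimension we call $n_\lambda$. We put $\nabla_\lambda=j_{\lambda*}\Lambda[d_\lambda]$ and $\Delta_\lambda=j_{\lambda!}\Lambda[d_\lambda]$ in $\mc H$. All functors are derived.
\end{itemize}

\section{Artin Vanishing}

\subsection{Locally Acyclic Sheaves on Affinoids}
For a point $x$ of a locally spatial diamond over $F$, let $\dim(x)$ be the transcendence degree over $k$ of the residue field of the valued field attached to the rank one generization of $x$. This number is unchanged by quasi-pro-\'etale maps. For any morphism, it is the sum of the corresponding numbers for the image point and for the geometric fiber.

An \emph{affinoid} will be a reduced affinoid $W=\Spa(R,R^\circ)$ of finite type over $F$, which we identify with its diamond. Its reduction is $\wt W=\mathrm{Spec}(R^\circ/R^{\circ\circ})$. An \'etale map to $\wt W$ lifts uniquely to the formal model, and so gives an \'etale map to $W$. We write $\Psi$ for the resulting direct image from $W_{\text{\'et}}$ to $\wt W_{\text{\'et}}$. A class in $H^m(W,A)$ then has a \emph{germ} in $\mc H^m(\Psi A)$ at each point of $\wt W$.

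A \emph{$p$-tower} over a spatial diamond $X$ is a cofiltered limit of finite \'etale covers $X_i\ra X$ in which all maps have $p$-power degree. Pullback along a $p$-tower is injective on cohomology. Quasi-compact \'etale objects and cohomology classes on the limit descend to some $X_i$ \cite[Propositions 11.23 and 14.9]{Sch}.

\begin{definition}
A complex $A$ on an affinoid $W$ is \emph{controlled} if there are
\begin{itemize}
\item a spatial diamond $X$, compactifiable and of finite $\mathrm{dim.trg}$ over $F$, with an action of a pro-$p$ open subgroup $H\subset G(E)$, and
\item a $p$-tower $W\ra X$,
\end{itemize}
such that $A$ is the pullback of a bounded ULA complex on $[X/H]$.
\end{definition}

The action of a small enough open subgroup of $H$ lifts to any given quasi-compact separated \'etale $X'\ra X$ (cf.\ \cite[\S2]{Sch2}). Hence we may replace $X$ by any $X_i$, and controlled complexes stay controlled on affinoids \'etale over $W$. They also stay controlled after extending $F$. ULA complexes are overconvergent and reflexive, and their Verdier duals are ULA \cite[\S IV.2]{FS}.

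\begin{lemma}\label{lem:tube}
Let $A$ be controlled, and suppose that $\alpha\in H^m(W,A)$ has nonzero germ at $z\in\wt W$. Then there are a complete algebraically closed extension $F'/F$ with residue field $k'$, a point $z'\in\wt W(k')$ over $z$, and an affinoid $U'\subset W_{F'}$ in the open tube of $z'$, such that $\alpha|_{U'}\ne0$.
\end{lemma}
\begin{proof}
Choose any $F'$ and any $z'$ over $z$. We first check that the germ at $z'$ is nonzero. If it is not, $\alpha$ vanishes on the lift of an affine \'etale neighborhood $V'$ of $z'$. Write $\cO_{F'}$ as the union of its finitely generated $\cO_F$-subalgebras $S$. For large $S$, the pointed neighborhood $(V',z')$ descends to $S\otimes k$, the descended section lands in $\ol{\{z\}}$, and $\alpha$ vanishes on the lift. Specialize along an $\cO_F$-point of $S$. We obtain an \'etale map $V\ra\wt W$ whose lift kills $\alpha$ and whose image meets $\ol{\{z\}}$. The image is open, so it contains $z$, which is a contradiction.

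We may now assume that $F'=F$ and that $z$ is closed. Choose $g_1,\dots,g_a\in R^\circ$ whose reductions vanish at $z$ and generate $\cO(\wt W)$ as an algebra. Let
\[ Z=\{|g_1|<1,\dots,|g_a|<1\} \]
be the preimage of $z$ under specialization. Its complement $V$ is a quasi-compact open. The open tube $Z^\circ=W\setminus\ol V$ is the union of the affinoids $\{|g_i|\le r\text{ for all }i\}$ with $r<1$. The functor $\Psi$ commutes with extension by zero from $V$ \cite[Corollary 3.5.11]{Hub}, so $\alpha|_Z\ne0$. The set $Z$ remains closed in the canonical compactification of $W$, because $R^\circ=\cO_F[g_1,\dots,g_a]+R^{\circ\circ}$. Thus $R\Gamma_c=R\Gamma$ on complexes supported on $Z$.

We may assume that $\alpha$ and $V$ descend to $X$ and that $V$ is $H$-stable. We keep the same letters for the descended objects. Let $B$ be the Verdier dual of $A$ on $[X/H]$. The complex $R\Gamma(Z,A)$ is the cone of $R\Gamma_c(V,A)\ra R\Gamma_c(X,A)$. By duality over $[\ast/H]$, its smooth dual is the fiber of $R\Gamma(X,B)\ra R\Gamma(V,B)$. Since $B$ is overconvergent, $R\Gamma(V,B)=R\Gamma(\ol V,B)$, and so this fiber is $R\Gamma_c(Z^\circ,B)$.

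As $H$ is pro-$p$, the smooth dual separates points. Hence $\alpha$ pairs nontrivially with a class in $H^{-m}_c(Z^\circ,B)$. That class comes from a quasi-compact open subset of $Z^\circ$, and $\alpha$ is nonzero there. It remains nonzero after pullback along the $p$-tower.
\end{proof}

Let $t=(t_1,\dots,t_s)$ be a map from an affinoid $U$ to the closed unit polydisc $\bb B^s$, and let $\ol\eta$ be a geometric generic point of $\bb A^s_k$. For an affine \'etale neighborhood $V$ of $\ol\eta$, let $U_V\ra U$ be the pullback of its lift. We set
\[ H^i_t(U,A):=\colim_VH^i(U_V,A)=H^i(\wt U_{\ol\eta},\Psi A). \]

\begin{remark}\label{rem:lift}
In Lemma \ref{lem:tube}, suppose that $z$ lies over the generic point of $\bb A^s_k$. Then $U'\ra W$ lifts to every $W_V$, because \'etale maps induce isomorphisms on tubes of closed points.
\end{remark}

\begin{theorem}\label{thm:artin}
Let $A$ be a controlled complex on an affinoid $W$, and suppose that $\mc H^j(A)_w=0$ whenever $j>-\dim(w)$. Then $H^i_t(W,A)=0$ for every $t:W\ra\bb B^s$ and every $i>-s$.
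\end{theorem}
\begin{proof}
Consider the triples $(U,z,m)$, with $U$ an affinoid \'etale over $W$ and $z\in\wt U$, such that $\mc H^m(\Psi A)_z\ne0$. Let $n$ be the maximum of $m+\dim\ol{\{z\}}$. It is finite, since $A$ is bounded and the $U$ have bounded cohomological dimension. By Artin's theorem on the affine scheme $\wt W_{\ol\eta}$, it suffices to show that $n\le0$.

Among the triples attaining $n$, take one for which $s=\dim\ol{\{z\}}$ is largest. After replacing $W$ by an affinoid \'etale over it, we have a class $\alpha\in H^m(W,A)$ with nonzero germ at $z$, where $m=n-s$. Choose $t:W\ra\bb B^s$ sending $z$ to the generic point. Call a rational subset $U\subset W$ \emph{live} if $\alpha\ne0$ in $H^m_t(U,A)$. Then $W$ is live, and a rational subset containing a live one is live.

\emph{Step 1. If $U$ is live, then $\alpha$ has nonzero germ at some $\zeta\in\wt U$ over the generic point.} By the maximality of $s$, the sheaf $\mc H^j(\Psi A)$ vanishes at the points of $\wt U_{\ol\eta}$ of dimension $\delta>0$ as soon as $j\ge m-\delta$. Artin's theorem gives $H^{m-j}(\wt U_{\ol\eta},\mc H^j(\Psi A))=0$ for $j<m$. Therefore $H^m_t(U,A)$ injects into the sections of $\mc H^m(\Psi A)$.

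Now let $g\in\cO^\circ(U)$. If $g(\zeta)\ne0$, then $U\cap\{|g|=1\}$ is live. If $g(\zeta)=0$, then $U\cap\{|g|\le r\}$ is live for some $r<1$, by Lemma \ref{lem:tube} and Remark \ref{rem:lift}.

\emph{Step 2. If $U$ is live and $g\in\cO(U)$, then $U\cap\{|g|\le1\}$ or $U\cap\{|g|\ge1\}$ is live.} Put $U(r)=U\cap\{|g|\le r\}$, and let $r_0$ be the infimum of the $r\ge1$ for which $U(r)$ is live. The intersection of the $U(r)$ with $r>r_0$ has the same rank one points as $U(r_0)$. Since $A$ is overconvergent,
\[ H^m_t(U(r_0),A)=\colim_{r>r_0}H^m_t(U(r),A), \]
and so $U(r_0)$ is live. If $r_0=1$, we are done. Otherwise, apply Step 1 to $U(r_0)$ and $g/c$, where $c\in F$ has $|c|=r_0$. By the minimality of $r_0$, the set $U\cap\{|g|=r_0\}$ must be live. It is contained in $\{|g|\ge1\}$.

\emph{Step 3.} Every finite rational cover is refined by iterated Laurent covers. Hence the rational subsets which are not live do not cover $W$, and there is a point $w$ all of whose rational neighborhoods are live. The class $\alpha$ is then nonzero on $\lim_{U\ni w,\,V}U_V$, and therefore on one of its connected components.

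By overconvergence, the cohomology of this component is the Galois cohomology, with coefficients in $A_w$, of a complete field $L$ of rank one. The field $L$ is the completion of an algebraic extension of the field of $w$, and its residue field contains a separable closure of $k(t_1,\dots,t_s)$. Its value group is divisible, so its inertia group is pro-$p$. Thus $\mathrm{cd}_\ell(L)\le\dim(w)-s$. It follows that $\mc H^j(A)_w\ne0$ for some
\[ j\ge m-(\dim(w)-s)=n-\dim(w). \]
The hypothesis now gives $n\le0$.
\end{proof}

\subsection{Convolution with Costandard Sheaves}
Schubert cells in the $B_{\mathrm{dR}}^+$-Grassmannian are usually not rigid spaces, so we first cover them by affinoids. Let $Y_0\subset\Gr_\lambda$ be the preimage of a big cell in $G/P_\lambda$. The root subgroups identify $Y_0$ with $\prod_{\langle\alpha,\lambda\rangle>0}B^+_{\mathrm{dR}}/\xi^{\langle\alpha,\lambda\rangle}$.

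\begin{lemma}\label{lem:cells}
A finite intersection of $G(F^\sharp)$-translates of $Y_0$ is an increasing union of quasi-compact opens $X$, each admitting a $p$-tower $W\ra X$ with $W$ affinoid. We may arrange that $W\ra\Gr_\lambda$ lifts to the loop group.
\end{lemma}
\begin{proof}
Choose two sections $u,v$ of $\cO(1)$, with $u$ vanishing at the untilt and $v$ not. If $J$ is a nilpotent Jordan block of size $a$, the matrix $u+vJ$ gives an exact sequence
\[ 0\ra\cO^a\ra\cO(1)^a\ra B^+_{\mathrm{dR}}/\xi^a\ra0. \]
Taking sections gives an $E^{d_\lambda}$-torsor $\mc{BC}(\cO(1))^{d_\lambda}\ra Y_0$. The surjection in the sequence lifts to $B^+_{\mathrm{dR}}$ on completed stalks, so this map lifts to the loop group.

The source is a perfectoid open polydisc \cite[Proposition II.2.2]{FS}. It is exhausted by closed polydiscs, which are subgroups. Each is a torsor over its image under a compact open subgroup of $E^{d_\lambda}$. The intersection of $Y_0$ with other translates is the locus where a polynomial $g$ on the big cell is nonzero. We exhaust it by the conditions $|g|\ge\epsilon$. By the tilting equivalence, these cut out rational subsets of the closed perfectoid polydiscs, and such subsets are perfections of affinoids.
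\end{proof}

Modifying the trivial bundle once or twice gives maps from $\Gr_\mu$ and from $\Gr_\mu\wt\times\Gr_\lambda$ to $\Bun_G$. They become cohomologically smooth after dividing by an open subgroup of $G(E)$, and the maps from the $\Gr_\mu$ are jointly surjective \cite[Proposition III.3.1, Theorem IV.1.19]{FS}. The next lemma follows the dimension count of \cite[\S4.2]{CS}.

\begin{lemma}\label{lem:dimension}
If the preimage of $\Bun_G^b$ in $\Gr_\mu\wt\times\Gr_\lambda$ is nonempty, then the maximum of $\dim(x)$ on it is $d_\mu+d_\lambda-d_b$.
\end{lemma}
\begin{proof}
Let $I$ be the space over this preimage which parametrizes isomorphisms of the last bundle with $\mc E_b$. Its geometric fibers are copies of $\mathrm{Aut}(\mc E_b)$. This group is an extension of $J_b(E)$ by positive Banach--Colmez spaces of total dimension $d_b$ \cite[Proposition III.5.1]{FS}. It is thus built from locally profinite groups and $d_b$ affine lines, and the maximum of $\dim(x)$ on it is $d_b$.

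Reading the modifications backwards makes $I$ a $G(E)$-torsor over a nonempty open subset of a twisted product of Schubert cells of total dimension $d_\mu+d_\lambda$. By Lemma \ref{lem:cells}, the maximum of $\dim(x)$ on $I$ is $d_\mu+d_\lambda$. The claim follows by additivity.
\end{proof}

\begin{theorem}\label{thm:costandard}
The object $\nabla_\lambda[n_\lambda]$ is right exact.
\end{theorem}
\begin{proof}
Let $p_1,p_2$ be the two smooth projections from the stack of modifications of type exactly $\lambda$. The kernels are ULA over $p_1$, so \cite[Proposition IV.2.19]{FS} gives
\[ \nabla_\lambda\star A=p_{2*}p_1^*A[d_\lambda],\qquad\Delta_\lambda\star A=p_{2!}p_1^*A[d_\lambda]. \]

We first treat $A=j_{b!}\pi[-d_b]$ with $\pi$ admissible. Fix $b'\in B(G)$. By Lemma \ref{lem:dimension}, there is a point $x$ of some $\Gr_\mu$ which lies over $b'$ and has $s:=\dim(x)=d_\mu-d_{b'}$. Choose $W\ra X\ni x$ as in Lemma \ref{lem:cells}. The lift to the loop group identifies the pullback of $p_2$ to $W$ with $W\times\Gr_\lambda$. Let $A'$ be the pullback of $A[d_\mu+d_\lambda]$ to $W\times\Gr_\lambda$, and let $\mc F$ be the pullback of $\nabla_\lambda\star A[d_\mu]$ to $W$. The complex $\mc F$ is controlled. We must show that its stalks over $x$ lie in degrees $\le n_\lambda-s$.

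Let $U$ be an affinoid \'etale over $W$, with a map $t:U\ra\bb B^s$. For a quasi-compact open $Y\subset\Gr_\lambda$, put
\[ H^i_t(Y)=\colim_VH^i(U_V\times Y,A'). \]
If $Y$ is one of the opens in Lemma \ref{lem:cells}, with affinoid cover $W'$, then $A'$ is controlled on $U\times W'$. It satisfies the hypothesis of Theorem \ref{thm:artin}, by Lemma \ref{lem:dimension}. Hence $H^i_t(Y)=0$ for $i>-s$.

Now $n_\lambda+1$ general translates of $Y_0$ cover $\Gr_\lambda$. Exhaust each by quasi-compact opens, and use the alternating \v Cech spectral sequence in the category of pro-systems. We find that
\begin{equation}\label{eq:prozero}
\text{the pro-system }Y\mapsto H^i_t(Y)\text{ is zero for }i>n_\lambda-s.
\end{equation}

Suppose that $\mc H^m(\mc F)$ has nonzero stalk at a point $w$ over $x$, with $m>n_\lambda-s$. Choose an \'etale neighborhood $U$ of $w$ and a class $\alpha\in H^m(U,\mc F)$ which is nonzero at $w$. After shrinking $U$, choose $t$ whose reductions are algebraically independent at $w$. Then $\alpha$ has nonzero germ at the specialization of $w$, which lies over the generic point. Lemma \ref{lem:tube} gives an affinoid $U'\subset U_{F'}$ with $\alpha|_{U'}\ne0$.

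We claim that $\alpha$ is nonzero on $U'\times Y$ for some quasi-compact $Y$. The class $\alpha|_{U'}$ descends to a stack $[X_i/H]$ which is cohomologically smooth over $\Bun_{G,F'}$. By smooth base change, it is a nonzero class on the corresponding $\Gr_\lambda$-bundle. The complex there is a Verdier dual. Its cohomology is therefore dual to compactly supported cohomology, and so equals the inverse limit of the cohomology groups of the quasi-compact opens. Pullback to $U'$ is injective on each of these groups, which proves the claim.

On the other hand, $\alpha$ defines a compatible system of classes in the $H^m_t(Y)$, and these vanish by \eqref{eq:prozero}. By Remark \ref{rem:lift}, $\alpha$ vanishes on every $U'\times Y$. This contradiction proves that $\nabla_\lambda[n_\lambda]\star A\in\pD^{\le0}$.

By Verdier duality, $\Delta_\lambda[-n_\lambda]\star j_{b*}\pi[-d_b]$ lies in $\pD^{\ge0}$ for every $\lambda$ and every admissible $\pi$. The kernel $\nabla_\lambda$ is both the left and the right dual of $\Delta_{-w_0\lambda}$ \cite[\S IV.2.3, \S VI.8]{FS}. Thus, for any $A\in\pD^{\le0}$,
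\[ \Hom\big(j_b^*(\nabla_\lambda[n_\lambda]\star A),\pi[-d_b-i]\big)=0\qquad(i>0). \]
If $A$ is compact, then so is the stalk in this formula \cite[Theorem V.4.1]{FS}. Its top cohomology is finitely generated, so it has an irreducible quotient. Hence the stalk lies in degrees $\le d_b$. Finally, the compact objects $j_{b!}(\mathrm{c\text{-}Ind}_K^{J_b(E)}\Lambda)[-d_b]$, for $K$ open and pro-$p$, generate $\pD^{\le0}$ under colimits and extensions.
\end{proof}

\section{The Derived Satake Category and Silting Complexes}

\subsection{The Derived Satake Functor}
We follow the grading conventions of \cite{AH2}. The group $\Gm$ acts on $\hg$ with weight $-2$, so linear functions have weight $2$, and the twist $\langle1\rangle$ lowers weights by one. For a scheme $X$ with an action of $\hat G\times\Gm$, we write $\Coh(X)$ for the bounded derived category of equivariant coherent sheaves.

In characteristic zero, the next statement is the theorem of Bezrukavnikov--Finkelberg \cite{BF}. We deduce the modular form from Riche's computation of Ext groups, using an argument with even cells of the kind found in \cite{Lur}.

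\begin{proposition}\label{prop:satake}
There is an exact monoidal functor $\Phi:\Coh(\hg)\ra\mc H$ extending $V\otimes\cO\mapsto\mc S_V$, with $\Phi(\mc F\langle1\rangle)=\Phi(\mc F)[1]$, which induces isomorphisms
\[ \bigoplus_n\Hom(\mc F,\mc G[n]\langle-n\rangle)\simeq\Hom(\Phi\mc F,\Phi\mc G). \]
\end{proposition}
\begin{proof}
The category $\mc H$ is monoidally equivalent to its analogue for the Witt vector Grassmannian \cite[Corollary VI.6.7]{FS}. That category is equivalent to its analogue in equal characteristic \cite{Ban,BC}, and hence, by specialization, to its analogue over $\bb C$. These equivalences respect the Schubert strata, the perverse $t$-structures and the Satake equivalences. We may therefore work over $\bb C$, where we use two results.
\begin{enumerate}
\item Convolution and fusion make $\mc H$ an $\bb E_3$-monoidal category \cite{Noc}.
\item For tilting modules $T,T'$, there are graded isomorphisms
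\begin{equation}\label{eq:riche}
\Ext^\bullet(\mc S_T,\mc S_{T'})\simeq\Hom_{\hat G}\big(T,T'\otimes\Sym(\hg^*[-2])\big),
\end{equation}
compatible with composition and given by the Satake equivalence in degree zero \cite[\S5]{Ric}. Both sides are insensitive to central isogenies of degree prime to $\ell$, so the isogeny class of $G$ does not matter.
\end{enumerate}

Let $\mc R=\Ind\,\D^b(\Rep(\hat G))$. Since $\D^b(\Rep(\hat G))$ is the bounded homotopy category of tilting modules, the Satake equivalence extends to an $\bb E_3$-functor $\mc R\ra\Ind\,\mc H$. Its image generates, so $\Ind\,\mc H$ is the category of modules over an $\bb E_3$-algebra $R$ in $\mc R$. Its monoidal structure depends only on the underlying $\bb E_2$-algebra. The sign in the fusion symmetry plays no role, because the center of $\hat G$ acts trivially on $R$.

We construct an $\bb E_2$-map from $S=\Sym(\hg^*[-2])$ to $R$. A module $M$ with a Weyl filtration has a finite right resolution by tilting modules, and $\Hom_{\hat G}(-,\Sym^n\hg^*)$ keeps this resolution exact. By \eqref{eq:riche}, we get $\Hom(M,R[i])=0$ for odd $i$.

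The algebra $S$ is graded by polynomial degree and is connected. It is therefore built by attaching, for each $n\ge1$, one $\bb E_2$-cell $Q_n$, its object of indecomposables in polynomial degree $n$. The shift $Q_n[2]$ is the degree $n$ part of the twofold bar construction \cite[\S13]{GKR}. This is the divided power $(\Sym^n\hg)^*$, in cohomological degree zero, and it has a Weyl filtration. The obstruction to extending a map over the $n$th cell lies in $\Hom((\Sym^n\hg)^*,R[3])=0$. Hence the map $\hg^*[-2]\ra R$ given by the identity in \eqref{eq:riche} extends to $S$.

The resulting monoidal functor from compact $S$-modules to $\mc H$ is bijective on $\Ext^0$ and $\Ext^2$ between tilting modules. The Koszul complex shows that the kernel of $\hg^*\otimes\Sym^{n-1}\hg^*\ra\Sym^n\hg^*$ has a good filtration. By \eqref{eq:riche}, every morphism of higher degree between the $\mc S_T$ is then a composite of morphisms of degree two. So the functor is surjective on all Ext groups between tilting modules, and it is bijective by counting dimensions. It is therefore an equivalence. We obtain $\Phi$ by precomposing with the functor which adds the $\Gm$-weight to the cohomological degree.
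\end{proof}

We fix $\Phi$ once and for all. Through it, the symmetric monoidal category $\mc Q:=\Ind\,\Coh(\hg)$ acts on $\mc D$, and we again write $\star$ for the action. The twist $\langle1\rangle$ acts as $[1]$.

\subsection{Silting Complexes}
Let $\hat B\subset\hat G$ be the negative Borel, with nilradical $\hat{\mathfrak n}$. For dominant $\lambda$, let $A_\lambda\in\Coh(\mc N)$ be the direct image of $\cO(\lambda)$ from the Springer resolution $\hat G\times^{\hat B}\hat{\mathfrak n}$. We regard objects of $\Coh(\mc N)$ as objects of $\Coh(\hg)$ by direct image.

\begin{lemma}\label{lem:AJ}
The object $A_\lambda\langle-n_\lambda\rangle[d]$ is right exact.
\end{lemma}
\begin{proof}
By the Koszul resolution in $\hat G/\hat B\times\hg$, the object $A_\lambda$ is built from shifts and twists of $H^j(\hat G/\hat B,\cO(\nu))\otimes\cO$, where $\lambda-\nu$ is a sum of distinct positive roots. Every Weyl conjugate of $\nu+\hat\rho$ is at most $\lambda+\hat\rho$, where $\hat\rho$ is the half sum of the positive roots of $\hat G$. By strong linkage \cite[II.6.13]{Jan}, all weights of these cohomology groups are at most $\lambda$. Thus $\Phi(A_\lambda)$ is supported on $\Gr_{\le\lambda}$.

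If all weights of $V$ are at most $\lambda$, then
\[ \Ext^\bullet(\mc S_V,\Phi A_\lambda)=\Ext^\bullet_{\hat B}(V,\lambda\otimes\Sym\,\hat{\mathfrak n}^*)=V(\lambda)^*, \]
placed in degree zero. Here we use that $H^\bullet(\hat B,\nu)=0$ unless $\nu\le0$, and that $H^\bullet(\hat B,\Lambda)=\Lambda$ \cite[II.4.10--11]{Jan}. It follows that $\Phi(A_\lambda)=j_{\lambda*}\mc Y[d_\lambda]$, where $\mc Y$ is an equivariant complex on $\Gr_\lambda$ with equivariant cohomology $\Lambda$.

Let $L$ be the Levi factor of $P_\lambda$. The stalk of $\mc Y$ is computed by an Eilenberg--Moore spectral sequence starting from $\mathrm{Tor}^{H^\bullet(BL)}(\Lambda,\Lambda)$, an exterior algebra in total degrees $[0,\dim L]$. So $\Phi(A_\lambda)$ is an extension of objects $\nabla_\lambda[-i]$ with $i\le\dim L$. Since $n_\lambda+\dim L=d-n_\lambda$, we conclude by Theorem \ref{thm:costandard}.
\end{proof}

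Equivariant vector bundles on an orbit $C$ are representations of $\Gm\ltimes Z_e$, where $z\in\Gm$ acts through $(h(z),z)\in\hat G\times\Gm$. We call these \emph{graded $Z_e$-modules}. The group $U_e$ raises weights, so each such module $M$ is filtered by the submodules $M_{\ge j}$, and the graded pieces $M_j$ are $\Zr$-modules. The restriction of $V\otimes\cO$ to $C$ is $V$, graded by $h$.

\begin{theorem}[Achar--Hardesty]\label{thm:AH}
Let $C$ be a nilpotent orbit, and put $\partial C=\ol C\setminus C$.
\begin{enumerate}
\item Tilting $\hat G$-modules restrict to tilting $\Zr$-modules \cite[Corollary 1.2]{AH3}.
\item Let $T$ be a tilting $\Zr$-module, placed in weight zero. There is an object $\mc S(C,T)\in\Coh(\mc N)$, supported on $\ol C$, whose restriction to $\mc N\setminus\partial C$ is the direct image of $T$ from $C$. It lies in the subcategory generated under extensions and summands by the objects
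\[ A_\lambda\langle-n_\lambda\rangle[a]\langle b\rangle,\qquad a+b\ge0. \]
\end{enumerate}
\end{theorem}

Part (2) is the agreement of the orbitwise co-$t$-structure with the supportive co-$t$-structure of \cite{AH1}, proved in \cite[\S\S6--7]{AH2}. The coheart is stable under $[n]\langle-n\rangle$, and we have used this to normalize $\mc S(C,T)$. Combining it with Lemma \ref{lem:AJ} gives the following.

\begin{corollary}\label{cor:silting}
The objects $\mc S(C,T)[d]$ are right exact.
\end{corollary}

\section{The Arthur Filtration}

\subsection{Exactness of Local Cohomology}
Let $Z\subset\hg$ be closed and stable under $\hat G\times\Gm$. The complexes supported on $Z$ form a thick tensor ideal of $\Coh(\hg)$. Localizing at it gives a triangle of idempotents
\[ \Gamma_Z\ra\cO\ra L_Z \]
in $\mc Q$, with $L_Z\otimes\mc Q=\Ind\,\Coh(\hg\setminus Z)$. We have $\Gamma_Z\otimes\Gamma_{Z'}=\Gamma_{Z\cap Z'}$ and $L_Z\otimes L_{Z'}=L_{Z\cup Z'}$, together with Mayer--Vietoris triangles \cite{BFa}. We write $\Gamma_ZA$ for $\Gamma_Z\star A$.

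\begin{lemma}
The object $\Gamma_{\mc N}$ acts on $\mc D$ as the identity.
\end{lemma}
\begin{proof}
The cone $\mc N$ is cut out by homogeneous invariant polynomials $g$ of positive degree. For each of them, $L_{\{g=0\}}A$ is a colimit of the shifts $A[2n\deg g]$. This vanishes if $A$ is bounded above, and such objects generate $\mc D$ under colimits.
\end{proof}

Let $Z\subset\mc N$ be a closed union of orbits, and let $C$ be an orbit which is open in $Z$. Put $Z'=Z\setminus C$ and $U=\hg\setminus Z'$, and let $i:C\ra U$ be the closed immersion. For a bounded complex $M$ of graded $Z_e$-modules, we define
\[ K(M):=i_*(M\otimes i^!\cO_U)\in\Coh(U)\subset\mc Q. \]
There is a counit $\epsilon:K(\Lambda)\ra\cO_U=L_{Z'}$.

The normal space $\mathfrak v=\hg/[e,\hg]$ is a $\Zr$-summand of $\hg$, so its weight spaces are tilting. Let $a_1,\dots,a_c$ be the highest weights of $\mathfrak{sl}_2$ on $\hg$. Then $\mathfrak v$ has weights $-a_j-2$, whose sum is $-d-c$. The group $Z_e$ acts trivially on $\det\mathfrak v$, because $C$ is symplectic. Hence
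\begin{equation}\label{eq:dualizing}
i^!\cO_U\simeq\cO_C[-c]\langle c+d\rangle.
\end{equation}

\begin{theorem}\label{thm:exact}
With this notation, the following hold.
\begin{enumerate}
\item If $M$ is a graded $Z_e$-module with weights $\le m$ and tilting weight spaces, then $K(M)[m]$ is right exact.
\item The objects $\Gamma_Z$ and $L_Z$ are right exact.
\item If $V$ is tilting and $m\ge m_{C'}(V)$ for all $C'\subset Z$, then $\Gamma_Z\otimes V[m]$ is right exact.
\end{enumerate}
\end{theorem}
\begin{proof}
We use induction on the number of orbits in $Z$, so we may assume (2) and (3) for $Z'$. Let $T$ be tilting of weight zero. By \eqref{eq:dualizing},
\[ K(T)=L_{Z'}\otimes\mc S(C,T)[-c]\langle c+d\rangle, \]
and this is right exact by Corollary \ref{cor:silting}. In weight $j$, the same module is $T\langle-j\rangle$. Filtering $M$ by weights proves (1).

Let $Q$ be the cone of $\epsilon$. It is right exact. For any $M$, the map $\epsilon\otimes i_*M$ is the counit $i_*i^!i_*M\ra i_*M$, which has a section. Therefore $i_*M\ra Q\otimes i_*M$ is zero, and $\colim_nQ^{\otimes n}$ kills all complexes on $U$ supported on $C$. On the other hand, the fiber $F_n$ of $\cO_U\ra Q^{\otimes n}$ is an extension of the objects
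\begin{equation}\label{eq:pieces}
K(\Lambda)\otimes Q^{\otimes j},\qquad0\le j<n,
\end{equation}
and these are supported on $C$. It follows that $\colim_nQ^{\otimes n}=L_Z$ and $\colim_nF_n=\Gamma_Z\otimes L_{Z'}$.

The object $K(\Lambda)\otimes V[m]=K(V)[m]$ is right exact, by (1) and Theorem \ref{thm:AH}(1). By \eqref{eq:pieces}, so is $\Gamma_Z\otimes L_{Z'}\otimes V[m]$. The triangle $\Gamma_{Z'}\ra\Gamma_Z\ra\Gamma_Z\otimes L_{Z'}$ now gives (3). Taking $V=\Lambda$ gives (2).
\end{proof}

\subsection{The Orbit of a Simple Perverse Sheaf}
We will use the following consequence of idempotence several times: if the map $\Gamma_ZA\ra A$ is zero, then $\Gamma_ZA=0$.

\begin{corollary}\label{cor:Serre}
The kernel of $\Gamma_Z$ is stable under perverse truncation. Its perverse objects are stable under subquotients and extensions.
\end{corollary}
\begin{proof}
It suffices to consider a triangle $A'\ra A\ra A''$ with $A'\in\pD^{\le0}$, $A''\in\pD^{\ge0}$ and $\Gamma_ZA=0$. Then $\Gamma_ZA''\simeq\Gamma_ZA'[1]$ lies in $\pD^{\le-1}$, so its map to $A''$ is zero. Thus $\Gamma_Z$ kills $A''$, and hence also $A'$.
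\end{proof}

\begin{proposition}\label{prop:orbit}
For a simple perverse sheaf $B$, there is a unique nilpotent orbit $C(B)$ such that $\Gamma_ZB\ne0$ if and only if $C(B)\subset Z$.
\end{proposition}
\begin{proof}
Consider the closed unions of orbits $Z$ with $\Gamma_ZB\ne0$. This family contains $\mc N$ and is stable under enlarging $Z$. We show that it is stable under intersection. Suppose that $\Gamma_{Z_1}B\ne0$ and $\Gamma_{Z_1\cap Z_2}B=0$. The map $\Gamma_{Z_1}B\ra B$ is nonzero and its source lies in $\pD^{\le0}$, so $B$ is a quotient of $\pH^0(\Gamma_{Z_1}B)$. Since $\Gamma_{Z_2}$ kills $\Gamma_{Z_1}B$, it kills $B$, by Corollary \ref{cor:Serre}.

The family therefore has a least element, which is nonempty. It is irreducible by Mayer--Vietoris, so it is the closure of an orbit.
\end{proof}

\begin{definition}
For an irreducible smooth representation $\pi$ of $J_b(E)$, we put $C(\pi):=C(\IC(b,\pi))$.
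\end{definition}

\subsection{Cohomological Degrees}
Fix a simple perverse sheaf $B$ and a nonzero tilting module $V$. Put $C=C(B)$ and $m=m_C(V)$, and abbreviate $\Gamma=\Gamma_{\ol C}$ and $L=L_{\ol C}$.

\begin{theorem}\label{thm:bound}
If $A\in\pD^{\le0}$, then $B$ is not a subquotient of $\pH^i(T_VA)$ for $i>m$. If $A\in\pD^{\ge0}$, the same holds for $i<-m$.
\end{theorem}
\begin{proof}
By Corollary \ref{cor:Serre}, $B$ is not a subquotient of the perverse cohomology of any object killed by $\Gamma$. For $A\in\pD^{\le0}$, consider the triangle $\Gamma T_VA\ra T_VA\ra LT_VA$. The first term lies in $\pD^{\le m}$ by Theorem \ref{thm:exact}(3), and the last is killed by $\Gamma$. This proves the first claim.

For $A\in\pD^{\ge0}$, put $Y={}^p\tau^{<-m}T_VA$. Then $\Gamma Y\in\pD^{<-m}$ and $T_{V^*}\Gamma Y\in\pD^{<0}$. Hence
\[ \Hom(\Gamma Y,Y)=\Hom(\Gamma Y,T_VA)=\Hom(T_{V^*}\Gamma Y,A)=0. \]
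So $\Gamma Y=0$, which proves the second claim.
\end{proof}

To see that the bound is attained, we must control the extension between the top two weight spaces of $V$.

\begin{lemma}\label{lem:odd}
Let $M$ be a graded $Z_e$-module concentrated in weight $-1$, and let $x:M[-1]\ra\Lambda$ be a morphism in $\Coh(C)$. Then $x^{\otimes n}=0$ for some $n$.
\end{lemma}
\begin{proof}
Let $\mathfrak u_1$ be the weight one part of $\mathrm{Lie}(U_e)$. The functions on $U_e$ of weights $0$ and $-1$ form an extension of $\mathfrak u_1^*$ by $\Lambda$, with class $x_0$. The extension of $M$ by $\Lambda$ defined by $x$ maps to this one, by taking matrix coefficients against the projection to weight zero. So we may assume that $x=x_0$.

Take $n=\dim\mathfrak u_1+1$, which is less than $\ell$. The map $x_0^{\otimes n}$ is invariant under the symmetric group. It therefore factors through $\Sym^n(\mathfrak u_1^*[-1])=(\bigwedge^n\mathfrak u_1^*)[-n]=0$.
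\end{proof}

\begin{theorem}\label{thm:sharp}
If $\ell\nmid\dim V_m$, then $B$ is a subquotient of $\pH^m(T_VA)$ for some perverse sheaf $A$.
\end{theorem}
\begin{proof}
We use the objects $K(M)$ for $Z=\ol C$. Note that $\cO_U\star B=B$. Since $\Gamma B\ne0$, formula \eqref{eq:pieces} shows that $K(\Lambda)\star B\ne0$. The map $K(\Lambda)\otimes\epsilon$ has a section, so $\epsilon\star B\ne0$. As $B$ is simple, $\epsilon\star B$ is surjective on $\pH^0$.

Let $T$ be the $\Zr$-module $V_m^*$, placed in weight zero. Put $M=T\otimes V$ and $X=K(T)\star B$. Then $X\in\pD^{\le0}$ and $T_VX=K(M)\star B$. By Theorem \ref{thm:exact}(1), the weight filtration of $M$ gives an exact sequence
\begin{equation}\label{eq:top}
\pH^{m-1}(K(M_{m-1})\star B)\ra\pH^m(K(M_m)\star B)\ra\pH^m(T_VX)\ra0.
\end{equation}
The trace $M_m\langle m\rangle=\mathrm{End}(V_m)\ra\Lambda$ has a section. Together with $\epsilon$, it gives a surjection from the middle term of \eqref{eq:top} onto $B$. We claim that this surjection vanishes on the first term.

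Put $P=M_{m-1}\langle m\rangle[-1]$, and let $x:P\ra\Lambda$ be the connecting map followed by the trace. The objects $K(P^{\otimes n})$ are right exact. Define
\[ y_n:=\epsilon\circ K(x^{\otimes n}):K(P^{\otimes n})\ra\cO_U. \]
The claim is that $y_1\star B=0$. If not, $y_1\star B$ is surjective on $\pH^0$. We show by induction that the same is then true of every $y_n\star B$, which contradicts Lemma \ref{lem:odd}.

The unit of adjunction gives a map $P\ra i^*K(P)$ whose composite with $i^*y_1$ is $x$. Its cone is an extension of the objects $P\otimes\bigwedge^j\mathfrak v[-j]$ with $j\ge1$. By the projection formula, we obtain a map
\[ u:K(P^{\otimes(n+1)})\ra K(P^{\otimes n})\otimes K(P),\qquad(y_n\otimes y_1)\circ u=y_{n+1}. \]
The module $\bigwedge^j\mathfrak v$ has tilting weight spaces and weights $\le-2j$. By Theorem \ref{thm:exact}(1), the cone of $u\star B$ lies in $\pD^{\le-1}$, so $u\star B$ is surjective on $\pH^0$. The same holds for $(y_n\otimes y_1)\star B$, by the inductive hypothesis and the right exactness of $K(P^{\otimes n})$. This completes the induction and proves the claim.

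Thus $B$ is a quotient of $\pH^m(T_VX)$. By Theorem \ref{thm:bound}, it is not a subquotient of $\pH^m(T_V({}^p\tau^{<0}X))$. We may therefore take $A=\pH^0(X)$.
\end{proof}

Fix a Weyl-invariant rational inner product on the cocharacters of the dual torus.

\begin{corollary}\label{cor:shortest}
Consider the dominant rational cocharacters $\eta$ with the following property: for every $\lambda$ and every perverse $A$, the sheaf $B$ is a subquotient of $\pH^i(T_{\mc T_\lambda}A)$ only if $i\le\langle\lambda,\eta\rangle$. Then $h_{C(B)}$ is the unique shortest such $\eta$.
\end{corollary}
\begin{proof}
The cocharacter $h=h_{C(B)}$ has the property, by Theorem \ref{thm:bound}. Use the inner product to choose a weight $\lambda$ which is a positive multiple of $h$. The top weight space of $h$ on $\mc T_\lambda$ is then the highest weight line. By Theorem \ref{thm:sharp}, any $\eta$ with the property satisfies $(h,h)\le(h,\eta)$. We conclude by the Cauchy--Schwarz inequality.
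\end{proof}

This argument used only properties (1) and (2) of Theorem \ref{thm:introA}, and $h_C$ determines $C$. The proof of that theorem is now complete. In particular, $C(\pi)$ does not depend on the choice of $\Phi$.

\section{The Weil--Deligne Parameter}
In this section, $G$ is split and $\ell>d(d+1)$. We fix $B=\IC(b,\pi)$ and put $C=C(\pi)$. The excursion algebra acts on $B$ through the character attached to $\phi^{\mathrm{FS}}_\pi$.

\subsection{The Weil Action on the Lefschetz Class}
Applying $\Phi$ to the tautological section $\cO\ra\hg\otimes\cO\langle2\rangle$ gives a class $\vartheta\in\Ext^2(\mc S_\Lambda,\mc S_{\hg})$. It induces a map $\vartheta_B:B\ra T_{\hg}(B)[2]$, and $W_E$ acts on the target.

\begin{lemma}\label{lem:weil}
For $w\in W_E$, we have $w\circ\vartheta_B=|w|^{-1}\vartheta_B$.
\end{lemma}
\begin{proof}
The Satake sheaves and the Hecke operators are defined over $\mathrm{Div}^1$. Hence the map $\Ext^2(\mc S_\Lambda,\mc S_V)\ra\Hom(B,T_V(B)[2])$ is $W_E$-equivariant. It suffices to show that $W_E$ acts on the source by $|\cdot|^{-1}$ when $V$ is a simple summand of $\hg$.

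For trivial $V$, the source is $H^2(BG)$, a sum of copies of $\Lambda(-1)$. Otherwise it is a line, by Proposition \ref{prop:satake}, and it is the equivariant $H^2$ of the costalk of $\mc S_V$ at the origin. Since $V$ is tilting, $\mc S_V$ is a parity sheaf \cite{MR}, so this line injects into $H^2_G(\Gr,\mc S_V)$. That group has a filtration with graded pieces $H^{2a}(BG)\otimes H^{2-2a}(\Gr,\mc S_V)$. With the normalization of the Satake equivalence given by $\sqrt q$, each piece is a sum of copies of $\Lambda(-1)$.
\end{proof}

\subsection{Joint Supports}
The prime $\ell$ does not divide the order of $\pi_1(\hat G)_{\mathrm{tors}}$, so we have the spectral action of \cite[Theorem X.0.1]{FS}. The simple object $B$ lives over a single connected component $\mc Z$ of the scheme of cocycles $Z^1(W_E,\hat G)$. Choose $w_1,\dots,w_n\in W_E$ which topologically generate $W_E$ modulo an open subgroup of wild inertia killed by $\mc Z$, and for which evaluation is a closed immersion $\mc Z\ra\hat G^n$ \cite[\S VIII.1]{FS}.

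We would like to speak of the support of $B$ in $\hat G^n\times\hg$. This does not require a coherent compatibility between the spectral action and the action of $\mc Q$. Let $\mc A=\cO(\hat G^n)$, an algebra in $\hat G$-modules under conjugation. The spectral action makes $B$ an $\mc A$-module in $\mc D$, which we denote by $\mathbf B$. The category of $\mc A$-modules in $\mc D$ carries an action of the category of $\mc A$-modules in $\mc Q$. The forgetful functor to $\mc D$ is conservative, $\mc Q$-linear, and preserves colimits. After forgetting, the $j$th tautological automorphism of $V\otimes\mc A$ acts on $T_V(B)$ as $w_j$.

\begin{lemma}\label{lem:diagonal}
As an equivariant bimodule, $\cO(\hat G)$ is a summand of a complex with $d+1$ terms of the form $V\otimes\cO(\hat G)\otimes\cO(\hat G)$.
\end{lemma}
\begin{proof}
There is an equivariant map $\hat G\ra\hg$ which sends $1$ to $0$ and is \'etale there. For the derived part, project $\Ad(g)-1$ onto $\mathrm{ad}(\hg)$ using the trace form. For the center, use the functions $\chi-1$, where $\chi$ runs through a basis of the characters of $\hat G$. The Koszul complex of this map has the skyscraper sheaf at $1$ as a summand. Now pull back along $(g,g')\mapsto g^{-1}g'$.
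\end{proof}

It follows that an equivariant coherent sheaf $\mc F$ on $\hat G^n\times\hg$ lies in the thick subcategory generated by the $\mc A\otimes V\otimes\mc F_0$, where $\mc F_0$ runs through the equivariant coherent $\cO(\hg)$-submodules of $\mc F$ (compare \cite[\S VIII.5]{FS}). So $\mc A$-modules in $\mc Q$ form the category $\Ind\,\Coh(\hat G^n\times\hg)$. We obtain idempotents $\Gamma_Y$ and $L_Y$ for all closed stable $Y\subset\hat G^n\times\hg$, and $\Gamma_{\hat G^n\times Z}$ is the pullback of $\Gamma_Z$. We say that a module is \emph{supported on $Y$} if it is killed by $L_Y$.

\begin{proposition}\label{prop:support}
The module $\mathbf B$ is supported on the set $Y$ of pairs $(\phi,x)\in\mc Z\times\hg$ such that $\phi^{\mathrm{ss}}=\phi_\pi^{\mathrm{FS}}$ and $\Ad(\phi(w))x=|w|^{-1}x$ for all $w\in W_E$.
\end{proposition}
\begin{proof}
We may impose the conditions one at a time. Take the Koszul complex of a finite-dimensional $\hat G$-stable space of equations for $\mc Z$. It is supported on $\mc Z$, and its restriction to $\mc Z$ has $\cO_{\mc Z}$ as a summand. Therefore $L_{\mc Z}$ restricts to zero on $\mc Z$, and $\mathbf B$ is supported on $\mc Z\times\hg$. Next, an invariant function vanishing at $\phi^{\mathrm{FS}}_\pi$ acts on $B$ by zero, so inverting it kills $\mathbf B$.

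It remains to treat the last equation for $w=w_j$. For this we may regard $\mathbf B$ as a module over the $j$th factor $\cO(\hat G)$. On $\hat G\times\hg$, consider the section
\[ \sigma(g,x)=\Ad(g)x-|w|^{-1}x \]
of the rank $d$ bundle $\mc V=\hg\otimes\cO\langle2\rangle$. By Lemma \ref{lem:weil}, the map $\sigma\star\mathbf B$ becomes zero in $\mc D$. A map with this property vanishes when composed with any map from a free module. By Lemma \ref{lem:diagonal}, $\mathbf B$ is a summand of a $(d+1)$-step extension of free modules, so any composite of $d+1$ such maps out of $\mathbf B$ is zero. In particular, the section $\sigma^{d+1}$ of $\Sym^{d+1}\mc V$ acts on $\mathbf B$ by zero.

Let $\mathbf B^\circ$ be the localization of $\mathbf B$ to the open set where $\sigma\ne0$. We must show that $\mathbf B^\circ=0$. This needs an argument, because inclusions of equivariant bundles need not split in characteristic $\ell$. On this open set, $\sigma^{d+1}$ is the inclusion of a subbundle, with extension class
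\[ \gamma:(\Sym^{d+1}\mc V/\cO)[-1]\ra\cO. \]
Since $\sigma^{d+1}\star\mathbf B^\circ=0$, the map $\gamma\star\mathbf B^\circ$ has a section, and so does $\gamma^{\otimes d}\star\mathbf B^\circ$. It is therefore enough to prove that $\gamma^{\otimes d}=0$.

The class $\gamma$ is pulled back from the classifying stack of the stabilizer $J=N^*\rtimes\GL(N)$ of a nonzero vector in $\Lambda^d$. Here $N$ is the quotient by that vector, of dimension $d-1$. As a $J$-module, $(\Sym^{d+1}(\Lambda^d)/\Lambda)^{\otimes d}$ is filtered by summands of the $N^{\otimes a}$ with $a\le d(d+1)<\ell$. In central weight $a<\ell$, the cohomology of the vector group $N^*$ is $\bigwedge^aN$, placed in degree $a$ \cite[I.4.27]{Jan}. Hence
\[ \Ext^d_J(N^{\otimes a},\Lambda)=\Ext^{d-a}_{\GL(N)}\Big(N^{\otimes a},\bigwedge\nolimits^aN\Big). \]
This vanishes for $a\ne d$ because both modules are tilting, and for $a=d$ because $\bigwedge^dN=0$. Thus $\gamma^{\otimes d}=0$.
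\end{proof}

\subsection{The Construction of the Parameter}
Put $Y_C=Y\cap(\hat G^n\times C)$. Suppose that $(\phi,e)\in Y_C$. Then $\phi(w)h(|w|^{1/2})$ lies in $Z_e$, and its projection to $\Zr$ is a continuous homomorphism $\phi_0:W_E\ra\Zr$. Taking the class of $\phi_0$ defines a $\hat G\times\Gm$-invariant morphism
\[ Y_C\ra(\Zr)^n/\!\!/\Zr. \]

This morphism has finite image. Indeed, $\phi_0\cdot h(|\cdot|^{-1/2})$ is a limit of conjugates of $\phi$, so its image in $\hat G^n/\!\!/\hat G$ is that of $\phi_\pi^{\mathrm{FS}}$. Moreover, for the reductive subgroup $H=\Zr\cdot h(\Gm)$, the map $H^n/\!\!/H\ra\hat G^n/\!\!/\hat G$ is finite \cite{Mar}. Thus $Y_C$ is a finite disjoint union of open and closed stable subsets $Y_\psi$, indexed by conjugacy classes of semisimple homomorphisms $\psi:W_E\ra\Zr$.

\begin{theorem}\label{thm:WD}
There is exactly one $\psi$ such that $\Gamma_{\ol C}\mathbf B$ is supported on $Y_\psi\cup(\hat G^n\times\partial C)$. The pair
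\[ \phi_\pi(w):=\psi(w)h(|w|^{-1/2}),\qquad N_\pi:=f \]
has the properties stated in Theorem \ref{thm:introB}.
\end{theorem}
\begin{proof}
Write $\Gamma=\Gamma_{\ol C}$ and $L=L_{\ol C}$. The closed sets $Y_\psi\cup(\hat G^n\times\partial C)$ meet pairwise in $\hat G^n\times\partial C$. By Proposition \ref{prop:support}, the module $\Gamma\mathbf B$ is supported on $Y_C\cup(\hat G^n\times\partial C)$. By Proposition \ref{prop:orbit}, it is nonzero and is killed by $\Gamma_{\partial C}$. Mayer--Vietoris therefore writes it as a direct sum indexed by the $\psi$.

It now suffices to show that $\Gamma B$ is indecomposable. Consider the exact sequence
\[ \Hom(B,B)\ra\Hom(\Gamma B,B)\ra\Hom(LB[-1],B). \]
The map $\Gamma B\ra B$ is surjective on $\pH^0$, so $LB\in\pD^{\le-1}$. The last term is then $\Hom(\pH^{-1}(LB),B)$, which vanishes by Corollary \ref{cor:Serre}. Hence $\mathrm{End}(\Gamma B)=\Hom(\Gamma B,B)=\Lambda$.

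Finally, $f\in C$ and $\Ad(\phi_\pi(w))f=|w|f$. The parameter $\phi_\pi$ lies in the closure of the conjugacy class of a parameter $\phi$ with $(\phi,e)\in Y_C$, so its semisimplification is $\phi_\pi^{\mathrm{FS}}$.
\end{proof}

\begin{remark}
The class of $\psi$ is unchanged when the list $w_1,\dots,w_n$ is enlarged, so it depends only on $\pi$ and the fixed functor $\Phi$. We have shown that the orbit of $N_\pi$ is independent of $\Phi$. We have not shown the same for $\psi$.
\end{remark}

\section{Applications}

\subsection{Examples}
\begin{example}\label{ex:trivial}
Let $\pi$ be the trivial representation of $G(E)$. The constant sheaf on the neutral component of $\Bun_G$ has stalks in degree $0$ and costalks in degree $2d_b$, so it is $\IC(1,\pi)$. For $\lambda$ in the coroot lattice, the cohomology sheaves of $T_{\mc T_\lambda}(\Lambda)$ are constant with values $H^i(\Gr,\mc S_{\mc T_\lambda})$. In particular, $\pi$ occurs in degree $\langle2\rho,\lambda\rangle$. By Theorem \ref{thm:bound}, $C(\pi)$ is the regular orbit.
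\end{example}

\begin{example}
Let $G=\GL_2$, and let $\pi$ be an irreducible representation of $G(E)$. We claim that $C(\pi)\ne0$ if and only if $\pi$ is a character. For characters, we twist Example \ref{ex:trivial} by a local system pulled back from $\Bun_{\Gm}$.

Conversely, suppose that $C(\pi)\ne0$, and apply Theorem \ref{thm:sharp} to the standard representation. It shows that $\pi$ is a subquotient of $H^2(\bb P^1,A)$ for some perverse $A$. The pullback of $A$ lies in degrees $\le1$ on the profinite set $\bb P^1(E)$, and in degree $0$ on its complement $\Omega$. Hence $H^2(\bb P^1,A)$ is a quotient of $H^2_c(\Omega,A)$. This group is generated by the top cohomology of finite covers in the Drinfeld tower. Each cover has finitely many components, and $\SL_2(E)$ has no nontrivial finite quotient. So $\SL_2(E)$ acts trivially, and $\pi$ is a character.

For instance, if $q\equiv-1\pmod\ell$, the space of locally constant functions on $\bb P^1(E)$ has length three. Its constituents share one semisimple parameter. The two characters have regular orbit, and the cuspidal constituent has zero orbit.
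\end{example}

Exactness at generic parameters, as studied in \cite{Ham,HL}, is the case of the zero orbit.

\begin{corollary}
Let $G$ be split and $\ell>d(d+1)$. Suppose that no nonzero nilpotent $N\in\hg$ satisfies $\Ad(\phi_\pi^{\mathrm{FS}}(w))N=|w|N$ for all $w$. Then, for $V$ tilting and $A$ perverse, $\pi$ can occur in $T_V(A)$ only in degree zero.
\end{corollary}
\begin{proof}
The parameter $\phi_\pi^{\mathrm{FS}}$ is the limit of the conjugates of $\phi_\pi$ under a cocharacter. If $N_\pi\ne0$, the corresponding limit of the line $\Lambda N_\pi$ in $\bb P(\hg)$ contradicts the hypothesis. So $C(\pi)=0$, and Theorem \ref{thm:bound} applies.
\end{proof}

\subsection{Torsion Cohomology of Shimura Varieties}
Let $(\mathbf G,X)$ be a Shimura datum of Hodge type whose Shimura varieties are compact. Let $G=\mathbf G_{\bb Q_p}$, which may be ramified, and let $K^p$ be a neat level away from $p$. We write $H^\bullet(\mathrm{Sh}_{K^p},\Lambda)$ for the colimit of the geometric \'etale cohomology over all levels at $p$.

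Daniels, van Hoften, Kim and Zhang \cite{DHKZ} construct a perverse sheaf $\mc F$ on the open substack of $\Bun_G$ reached from the trivial bundle by a modification of the relevant type. They give an isomorphism of $G(\bb Q_p)$-representations
\[ H^{d_\mu+i}(\mathrm{Sh}_{K^p},\Lambda)\simeq H^i(j_1^*T_V\mc F), \]
where we ignore Tate twists. Here $V$ is the minuscule representation attached to $\mu$, or its dual, according to conventions.

\begin{corollary}\label{cor:Shimura}
Assume that $\ell\ne p$ and $\ell>\dim G$. If an irreducible representation $\pi$ of $G(\bb Q_p)$ is a subquotient of $H^{d_\mu+i}(\mathrm{Sh}_{K^p},\Lambda)$, then $|i|\le\langle\mu,h_{C(\pi)}\rangle$.
\end{corollary}
\begin{proof}
The complex $j_1^*T_V\mc F$ does not depend on how $\mc F$ is extended to $\Bun_G$, so we may choose a perverse extension. Since $j_1$ is open, $\IC(1,\pi)$ is a subquotient of $\pH^i(T_V\mc F)$. Minuscule representations are tilting, and $m_{C(\pi)}(V)=\langle\mu,h_{C(\pi)}\rangle$. We conclude by Theorem \ref{thm:bound}.
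\end{proof}

\end{document}
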